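\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{assumption}{Assumption}
\newtheorem{example}{Example}
\newcommand{\R}{\mathbb{R}}

\title{Competitive Equilibrium in Linear Fisher Markets\\ as a Linear Program of Strongly Polynomial Size}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Competitive equilibria of linear Fisher markets are rational and can be computed in strongly polynomial time. Yet the known programs that capture them, beginning with that of Eisenberg and Gale, are nonlinear. Chaudhury, Kroer, Mehta, Nan and Yang recently found a linear program (LP) for a related labor market, and pointed to the long-standing problem of finding one for the Fisher market itself.

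We give such an LP. For every valuation matrix with $n$ buyers and $k$ goods, we construct an explicit LP with $O(nk^3(n+k)\log(n+k))$ variables and constraints in which the budgets appear only on the right-hand side. For every positive real budget vector, its optimal solutions project exactly onto the equilibrium prices and spending. The number of variables and constraints does not depend on the numerical data. For integer valuations, the coefficients are rational and can be written down in polynomial time. The construction extends to spending-constraint utilities and to labor markets with an initial stock of each task.

We also show why simpler formulations fail. No LP exists in the variables of the classical programs, with any number of constraints, already for four goods. No LP exists with the valuations only in the objective, as they are in the labor market. For Fisher markets with chores, no LP formulation of any size exists.
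\end{abstract}

\section{Introduction}

The linear Fisher market is the basic model of equilibrium computation. Buyers with fixed budgets and linear utilities purchase divisible goods, and a \emph{competitive equilibrium (CE)} consists of prices and optimal purchases that clear the market. The problem resembles linear programming in many ways. Its solutions are rational, they can be supported on forests, and they can be found by pivoting~\cite{Eaves,Adsul}, by primal-dual methods~\cite{DPSV}, and in strongly polynomial time~\cite{Orlin,Vegh}. Nevertheless, the programs known to capture them have nonlinear objectives~\cite{EG,Shmyrev,Adsul,Cole}.

Chaudhury, Kroer, Mehta, Nan and Yang~\cite{Labor} recently studied a labor market, where the fixed supply is replaced by workers with earning requirements. They showed that its equilibria are the optimal solutions of a linear program (LP). The objective of this LP consists of logarithms of the valuations, and its right-hand side consists of the budgets and earning requirements. They describe the corresponding question for the Fisher market as an important open problem, and trace it to~\cite{DPSV,Adsul,GMSV}:
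\begin{center}
\emph{Are the equilibria of a linear Fisher market the optimal solutions of a linear program?}
\end{center}
Their logarithmic change of variables does not apply here, since the fixed supply adds the sum of the prices to the dual objective. In this paper we answer the question by a different route.

\subsection{Our Contributions and Technical Highlights}

There are $n$ buyers and $k$ goods, each in unit supply. Buyer $i$ has budget $B_i$ and value $v_{i\ell}$ for good $\ell$. As in~\cite{Labor}, we describe a CE by the prices $p_\ell$ and the amounts $b_{i\ell}$ spent, so that the allocation is $x_{i\ell}=b_{i\ell}/p_\ell$.

\paragraph{What Counts as an LP Formulation?}
Some restriction is needed, as one could compute the equilibrium and then write an LP that states it. We ask for the property that the labor market LP has: the budgets enter only through the right-hand side. Thus an \emph{LP formulation} for $v$ is a program
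\begin{equation}\label{eq:form}
\min\; w\cdot z\quad\text{s.t.}\quad Az\ge DB+d,
\end{equation}
where $A,D,d,w$ depend on $v$ alone. The variables $z$ include $(p,b)$, and for \emph{every real} $B>0$ the optimal solutions must project onto the set of CE.

The LP is fixed before the budgets are known, so it cannot contain a precomputed equilibrium. The standard encoding of an algorithm as an LP~\cite{DLR} does not qualify either, as it reads the bits of $B$ and grows with their number. Nor does a polyhedral approximation of the Eisenberg--Gale program suffice, as it guarantees only an approximate CE.

\begin{theorem*}[Informal; see Theorem~\ref{thm:main}]
Every linear Fisher market has an LP formulation with $O(nk^3(n+k)\log(n+k))$ variables and constraints. For integer valuations, it has rational coefficients and can be constructed in polynomial time.
\end{theorem*}

Minimizing out all variables except $b$ gives another reading of the theorem. The entropy objective of Shmyrev's program~\cite{Shmyrev} can be replaced by a convex polyhedral function of $b$, with a small LP description, that has the same minimizers for all budgets.

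\paragraph{Price Adjustment without Branching.}
A fixed sequence of LPs can be merged into one LP if each depends on the earlier solutions only through its right-hand side. The known exact algorithms are not of this kind. They test which edges have maximum bang per buck, and they multiply sets of prices by computed factors. The first operation is discontinuous and the second is nonlinear. We design a price adjustment that needs neither.

It maintains a lower bound $q$ on the equilibrium prices $p^*$. Since $p^*$ sums to the total budget, the deficit $\Delta=\sum_\ell(p^*_\ell-q_\ell)$ is known. We spread the deficit evenly, and route the budgets to the revenues $q_\ell+\Delta/k$ by a transportation LP with costs $-\log v_{i\ell}$. A Bellman--Ford recursion then turns the optimal flow into a new lower bound, in which some good reaches its full revenue. So the deficit shrinks by the factor $1-1/k$.

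\begin{example}
Take one buyer with budget $4$ and values $(1,3)$, so that $p^*=(1,3)$. From $q=0$, the revenues are $(2,2)$. The highest prices not exceeding them at which the buyer accepts both goods are $(2/3,2)$. The next round gives $(8/9,8/3)$. On their own, these steps approach $p^*$ and never reach it.
\end{example}

\paragraph{Reaching the Exact Equilibrium.}
An edge whose flow is large compared to $\Delta$ must have maximum bang per buck at equilibrium. Strongly polynomial algorithms fix such edges and jump ahead~\cite{Orlin,Vegh,GargVegh}. We perform the jump with a second LP, whose right-hand side moves continuously from ``this edge carries little money'' to ``this edge has maximum bang per buck''. After the jump, the deficit is at most a polynomial multiple of the largest equilibrium flow not yet detected. There are fewer than $n+k$ such flows, and this makes the deficit exactly zero after a number of rounds that depends only on $n$ and $k$.

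\paragraph{Simpler Formulations Do Not Exist.}
Our LP uses auxiliary variables and has valuations in its constraints. Both features are necessary, and it also matters that the items are goods.

\begin{theorem*}[Informal; see Theorem~\ref{thm:limits}]
In general, there is no LP formulation whose only variables are the prices, the spending and the inverse bang per buck. There is none whose constraints are independent of the valuations. For chores, there is none at all.
\end{theorem*}

\paragraph{Beyond Linear Buyers.}
In Appendix~\ref{app:segments} we extend the construction to spending-constraint utilities, and to markets that have both workers and a fixed supply.

\subsection{Summary and Discussion}

The three markets compared in~\cite{Labor} fall into three classes. Labor markets have an LP with the valuations in the objective alone. Goods markets have a polynomial-size LP, but need the valuations in the constraints. Chores markets have no LP formulation.

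Our result concerns formulations. Solving the LP is slower than running Orlin's algorithm~\cite{Orlin}, and its objective has geometrically decreasing weights. We leave two questions open.
\begin{itemize}
\item \emph{Exchange markets.} Does a similar construction exist when incomes depend on prices? Our analysis uses the fact that the sum of the equilibrium prices is known in advance.
\item \emph{Size.} How close to $nk$ can the size of an LP formulation be?
\end{itemize}

\subsection{Related Work}

\paragraph{CE with goods.}
Cole et al.~\cite{Cole} relate the Eisenberg--Gale and Shmyrev programs by duality. Closest to an LP is the program of Adsul et al.~\cite{Adsul}, whose optimum is a vertex of a polytope but whose objective is nonlinear. Garg et al.~\cite{GMSV} pursue simplex-like algorithms further. The idea of revealing equilibrium edges through large flows is taken from Orlin~\cite{Orlin} and V\'egh~\cite{Vegh}. Restarting from an LP over the revealed edges is the approach of Garg and V\'egh~\cite{GargVegh}. Our contraction step is similar in spirit to domain reduction for M-convex functions~\cite{Shioura}.

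\paragraph{CE with chores.}
Bogomolnaia et al.~\cite{BMSY} show that a CE with chores cannot be selected continuously as the disutilities vary. Our example is the analogue for varying earning requirements. Computing an exact CE with chores was recently shown to be CLS-complete~\cite{Liu,KMN}.

\paragraph{LP representations of piecewise linear maps.}
Every continuous piecewise affine map can be obtained from a parametric LP~\cite{HGL}. That construction lists the pieces, and a Fisher market can have exponentially many. Hertrich and Sering~\cite{HS} give a polynomial-size branch-free computation of maximum flows, and differences of small LPs are studied in~\cite{HL,BHKL}. The replacement of priorities by weights, which we use to merge LPs, is classical~\cite{SS}.

\section{Model and Preliminaries}

We write $a_+=\max\{a,0\}$ and $T=\sum_iB_i$. For a vector $p$ and an index set $G$, we write $p(G)=\sum_{\ell\in G}p_\ell$. Budgets are positive reals.

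\begin{assumption}\label{ass}
Every row and every column of $v\in\R_+^{n\times k}$ has a positive entry. The valuations are scaled so that all positive entries lie in $[1,U]$.
\end{assumption}

A \emph{spending matrix} is a matrix $b\ge0$ with $\sum_\ell b_{i\ell}=B_i$ for all $i$. Its \emph{revenue} is its vector of column sums. The inverse bang per buck of buyer $i$ at prices $p\ge0$ is
\[
\beta_i(p)=\min\{p_\ell/v_{i\ell}: v_{i\ell}>0\}.
\]

\begin{definition}[Competitive Equilibrium]
A pair $(p,b)$ is a CE if $b$ is a spending matrix with revenue $p>0$, and $b_{i\ell}>0$ implies $p_\ell=v_{i\ell}\beta_i(p)$.
\end{definition}

Under Assumption~\ref{ass}, a CE exists and its prices $p^*$ are unique~\cite{EG}. Let $\beta^*=\beta(p^*)$. We call a pair $(i,\ell)$ an \emph{edge}, and an \emph{MBB edge} (maximum bang per buck) if $p^*_\ell=v_{i\ell}\beta^*_i$.

\begin{definition}[LP Formulation]
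A tuple $(A,D,d,w)$ is an LP formulation for $v$ if, for every $B\in\R^n_{>0}$, the projection of the optimal set of~\eqref{eq:form} onto designated coordinates $(p,b)$ is the set of CE of the market $(v,B)$.
\end{definition}

All our lower bounds on $p^*$ come from the following quantitative form of the usual gross substitutes argument.

\begin{lemma}[Comparison]\label{lem:compare}
Let $\pi,\alpha\ge0$ satisfy $v_{i\ell}\alpha_i\le\pi_\ell$ for all $i,\ell$. Let $g$ be a spending matrix, and let $t_\ell$ be the sum of $g_{i\ell}$ over the buyers $i$ with $v_{i\ell}\alpha_i=\pi_\ell$. Then
\[
\sum_\ell(\pi_\ell-p^*_\ell)_+\le\sum_\ell(\pi_\ell-t_\ell)_+ .
\]
\end{lemma}
\begin{proof}
Let $G=\{\ell:\pi_\ell>p^*_\ell\}$ and $I=\{i:\alpha_i>\beta^*_i\}$. If $\ell\in G$ and $v_{i\ell}\alpha_i=\pi_\ell$, then $v_{i\ell}\alpha_i>p^*_\ell\ge v_{i\ell}\beta^*_i$, so $i\in I$. Hence $t(G)\le B(I)$.

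If $i\in I$ and $(i,\ell)$ is an MBB edge, then $\pi_\ell\ge v_{i\ell}\alpha_i>v_{i\ell}\beta^*_i=p^*_\ell$. So at equilibrium the buyers in $I$ spend only on $G$, and $B(I)\le p^*(G)$. Therefore $\pi(G)-p^*(G)\le\pi(G)-t(G)$.
\end{proof}

\section{Transportation Programs}\label{sec:transport}

For a cost matrix $c$ and a vector $r\ge0$ with sum $T$, consider
\begin{equation}\label{eq:transport}
\min_{f\ge0}\; c\cdot f\quad\text{s.t.}\quad \sum_\ell f_{i\ell}=B_i\;\;\forall i,\qquad \sum_if_{i\ell}=r_\ell\;\;\forall\ell. \tag{$\mathrm{Tr}(c,r)$}
\end{equation}
This is the buyers' side of the labor market LP. To allow rational costs later, we isolate the property of the logarithm that we need.

\begin{definition}
A cost matrix $c$ is \emph{faithful} if the following holds for any two lists of edges $e_1,\dots,e_h$ and $e'_1,\dots,e'_h$ with $h\le k$ and $\prod_jv_{e_j}>0$:
\[
\operatorname{sign}\Big(\sum_jc_{e'_j}-\sum_jc_{e_j}\Big)=\operatorname{sign}\Big(\prod_jv_{e_j}-\prod_jv_{e'_j}\Big).
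\]
\end{definition}

For example, take $c_e=-\log v_e$ if $v_e>0$, and $c_e=1+k\log U$ otherwise. Fix a faithful $c$.

We identify a cycle of the complete buyer--good graph with a vector $z$ that is alternately $+1$ and $-1$ on its edges. To break ties, let $\tilde c=c+\eta\tau$, where the entries of $\tau$ are $2^1,\dots,2^{nk}$. Since $\tau\cdot z\ne0$ for every cycle, we can fix $\eta>0$ so that every cycle satisfies $\tilde c\cdot z\neq0$, and $c\cdot z<0$ implies $\tilde c\cdot z<0$. For integer $c$, the value $\eta=2^{-nk-1}$ works. A flow is optimal if and only if it has no improving cycle, so $\tilde c$-optimal flows are $c$-optimal.

The \emph{exchange graph} of a spending matrix $f$ is a directed multigraph on the goods. It has an arc $\ell'\to\ell$ of \emph{gain} $v_{i\ell}/v_{i\ell'}$ for each $i$ with $f_{i\ell}>0$ and $v_{i\ell'}>0$. The gain of a walk is the product of the gains of its arcs.

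\begin{lemma}\label{lem:transport}
Let $f$ be optimal for $\mathrm{Tr}(\tilde c,r)$, and let $f^*$ be optimal for $\mathrm{Tr}(\tilde c,p^*)$.
\begin{enumerate}
\item[(a)] Every closed walk in the exchange graph of $f$ has gain at least $1$.
\item[(b)] The optimal solutions of $\mathrm{Tr}(c,p^*)$ are exactly the equilibrium spending matrices. In particular, $(p^*,f^*)$ is a CE.
\item[(c)] The matrix $f^*$ has fewer than $n+k$ positive entries, and $|f_e-f^*_e|\le\sum_\ell(p^*_\ell-r_\ell)_+$ for every edge $e$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) It suffices to consider a simple directed cycle, which has at most $k$ arcs. For each of its arcs, move the same small amount of money from $(i,\ell)$ to $(i,\ell')$. This preserves all row and column sums. If the gain were less than $1$, faithfulness would show that $c\cdot f$ decreases.

(b) Let $b^*$ be an equilibrium spending matrix, and let $b$ be feasible for $\mathrm{Tr}(c,p^*)$. By flow decomposition, $b-b^*$ is a positive combination of cycles $z$ whose signs agree with those of $b-b^*$. The negative edges of such a cycle carry money in $b^*$, so they are MBB edges. The positive and the negative edges cover the same buyers and goods. Hence
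\[
\prod_{z_{i\ell}=1}v_{i\ell}\;\le\;\prod_{z_{i\ell}=1}\frac{p^*_\ell}{\beta^*_i}\;=\;\prod_{z_{i\ell}=-1}\frac{p^*_\ell}{\beta^*_i}\;=\;\prod_{z_{i\ell}=-1}v_{i\ell}.
\]
So $c\cdot z\ge0$, with equality if and only if all edges of $z$ are MBB edges. A non-MBB edge lies on one of these cycles if and only if $b$ uses it. Thus $c\cdot b\ge c\cdot b^*$, with equality if and only if $b$ uses only MBB edges.

(c) A cycle $z$ in the support of $f^*$ could be pushed in both directions, which would give $\tilde c\cdot z=0$. So the support is a forest.

Decompose $f-f^*$ into cycles and simple paths whose signs agree with it. If a cycle $z$ occurred, then $f-\epsilon z$ and $f^*+\epsilon z$ would be feasible for their respective programs for small $\epsilon>0$, again giving $\tilde c\cdot z=0$. So only paths occur. They join goods with $r_\ell<p^*_\ell$ to goods with $r_\ell>p^*_\ell$, and their total weight is $\sum_\ell(p^*_\ell-r_\ell)_+$.
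\end{proof}

From now on, $f^*$ denotes this fixed equilibrium flow. It is used only in the analysis.

\section{A Branch-Free Price Adjustment}\label{sec:rounds}

A \emph{round} takes a vector $q$ with $0\le q\le p^*$ and returns a vector $q^+$. Put $\Delta=T-\sum_\ell q_\ell$, so that $q_\ell\le p^*_\ell\le q_\ell+\Delta$ for all $\ell$. The round has four steps.

\begin{enumerate}
\item \textbf{Route.} Set $r_\ell=q_\ell+\Delta/k$, and let $f$ be optimal for $\mathrm{Tr}(\tilde c,r)$.

\item \textbf{Certify.} Set $\pi^0=r$ and compute $\pi=\pi^{k-1}$ from the recursion
\begin{equation}\label{eq:bf}
\pi^{h+1}_\ell=\min\Big\{r_\ell,\;\min_i\max\big\{v_{i\ell}\beta_i(\pi^h),\;r_\ell-nf_{i\ell}\big\}\Big\}.
\end{equation}

\item \textbf{Jump.} Define allowances for the money and for the price slack on each edge:
\[
X_{i\ell}=2(f_{i\ell}-2\Delta)_+,\qquad
S_{i\ell}=\big(q_\ell-v_{i\ell}\beta_i(q)+\Delta-(U+1)(f_{i\ell}-\Delta)_+\big)_+ .
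\]
Let $(g,\hat\pi,\alpha,Y)$ be any optimal solution of
\begin{equation}\label{eq:jump}
\begin{aligned}
\min_{g,\hat\pi,\alpha,Y\ge0}\quad & Y\\
\text{s.t.}\quad & \textstyle\sum_\ell g_{i\ell}=B_i,\quad \sum_ig_{i\ell}=\hat\pi_\ell &&\forall\, i,\ell\\
& 0\le\hat\pi_\ell-v_{i\ell}\alpha_i\le S_{i\ell} &&\forall\, i,\ell\\
& g_{i\ell}\le X_{i\ell}+Y &&\forall\, i,\ell.
\end{aligned}\tag{Jump}
\end{equation}

\item \textbf{Update.} Set $q^+_\ell=\max\{q_\ell,\;\pi_\ell,\;\hat\pi_\ell-nkY\}$.
\end{enumerate}

In~\eqref{eq:bf}, a buyer who spends on good $\ell$ asks that its price be lowered until it is one of her best goods. She can lower it by at most $nf_{i\ell}$. This limit removes the need to test whether $f_{i\ell}>0$.

\subsection{Convergence Analysis}

We first analyze the recursion on an arbitrary graph.

\begin{lemma}\label{lem:bf}
Consider a directed multigraph on $[k]$ in which arc $a$ has a gain $\gamma_a\ge0$ and a floor $\theta_a\in\R$. Suppose every closed walk has gain at least $1$. For $r\ge0$, let $\pi^0=r$ and
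\[
\pi^{h+1}_\ell=\min\Big\{r_\ell,\;\min_{a:\ell'\to\ell}\max\{\gamma_a\pi^h_{\ell'},\theta_a\}\Big\}.
\]
Then $\pi^k=\pi^{k-1}\ge0$, and $\pi^{k-1}_\ell=r_\ell$ for some $\ell$.
\end{lemma}
\begin{proof}
The recursion is monotone and $\pi^1\le\pi^0$, so the iterates are nonincreasing. They are clearly nonnegative. Say that $\ell$ \emph{drops} at time $h$ if $\pi^h_\ell<\pi^{h-1}_\ell$. In that case the minimum is attained by an arc $a:\ell'\to\ell$, and $\pi^h_\ell\ge\gamma_a\pi^{h-1}_{\ell'}$. If $h\ge2$, then $\ell'$ drops at time $h-1$, since otherwise $a$ would have given the same value one step earlier.

Suppose some good drops at time $k$. Tracing back gives a walk $\ell_0,\dots,\ell_k$ along such arcs, where $\ell_h$ drops at time $h$ for all $h\ge1$. Some good repeats, say $\ell_j=\ell_h=\ell$ with $j<h$. The closed walk between the two visits has gain at least $1$. So $\pi^h_\ell\ge\pi^j_\ell\ge\pi^{h-1}_\ell$, a contradiction.

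For the last claim, induction on $h$ shows the following. If $\pi^h_\ell<r_\ell$, then there is a nonempty walk from some $\ell'$ to $\ell$ whose gain $\gamma$ satisfies $\gamma r_{\ell'}\le\pi^h_\ell$. Suppose $\pi^{k-1}_\ell<r_\ell$ for all $\ell$. Then $r>0$, and every $\ell$ is reached from some $\ell'$ by a walk of gain less than $r_\ell/r_{\ell'}$. Following these walks backwards until a good repeats gives a closed walk of gain less than $1$, a contradiction.
\end{proof}

\begin{lemma}[Contraction]\label{lem:contract}
Step 2 returns $\pi\le p^*$, and $\pi_\ell=q_\ell+\Delta/k$ for some $\ell$.
\end{lemma}
\begin{proof}
In~\eqref{eq:bf}, the terms with $f_{i\ell}=0$ are at least $r_\ell$ and can be omitted. After expanding $\beta_i$, what remains is the recursion of Lemma~\ref{lem:bf} on the exchange graph of $f$, with floors $r_\ell-nf_{i\ell}$. By Lemma~\ref{lem:transport}(a), that lemma applies. So $\pi$ is a fixed point of~\eqref{eq:bf}, and $\pi_\ell=r_\ell$ for some $\ell$.

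Let $\alpha=\beta(\pi)$. If $v_{i\ell}\alpha_i<\pi_\ell$, the fixed point equation gives $\pi_\ell\le r_\ell-nf_{i\ell}$. So these buyers together spend at most $r_\ell-\pi_\ell$ on good $\ell$, and the remaining buyers spend at least $\pi_\ell$ on it. Lemma~\ref{lem:compare}, with $g=f$, gives $\pi\le p^*$.
\end{proof}

\subsection{Reaching an Exact Equilibrium}

Let $\mu(\Delta)$ be the largest entry of $f^*$ that is less than $6\Delta$, or $0$ if there is none.

\begin{lemma}[Jump]\label{lem:jump}
Program~\eqref{eq:jump} has an optimal solution. Every optimal solution satisfies $Y\le\mu(\Delta)$, and $\hat\pi_\ell-nkY\le p^*_\ell$ for all $\ell$.
\end{lemma}
\begin{proof}
Since $r\ge q$, Lemma~\ref{lem:transport}(c) gives $|f_e-f^*_e|\le\Delta$ for all $e$. In particular, every edge with $f_e>\Delta$ is an MBB edge.

We claim that $(f^*,p^*,\beta^*,\mu(\Delta))$ is feasible. If $f_{i\ell}>\Delta$, then $p^*_\ell-v_{i\ell}\beta^*_i=0\le S_{i\ell}$. If $f_{i\ell}\le\Delta$, then
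\[
p^*_\ell-v_{i\ell}\beta^*_i\le q_\ell+\Delta-v_{i\ell}\beta_i(q)=S_{i\ell}.
\]
For the last constraint, either $f^*_e<6\Delta$ and so $f^*_e\le\mu(\Delta)$, or $X_e\ge2(f^*_e-3\Delta)\ge f^*_e$. This proves the claim. As $Y\ge0$, an optimum exists, and it has $Y\le\mu(\Delta)$.

Next we show that $X_{i\ell}>0$ implies $S_{i\ell}=0$. Here $f_{i\ell}>2\Delta$, so $(i,\ell)$ is an MBB edge. Positive valuations are at least $1$, so $\beta^*_i\le\beta_i(q)+\Delta$. Hence
\[
q_\ell-v_{i\ell}\beta_i(q)+\Delta\le v_{i\ell}\big(\beta^*_i-\beta_i(q)\big)+\Delta\le(U+1)\Delta\le(U+1)(f_{i\ell}-\Delta),
\]
and $S_{i\ell}=0$.

It follows that, in any feasible solution, an edge with $v_{i\ell}\alpha_i<\hat\pi_\ell$ has $X_{i\ell}=0$ and so $g_{i\ell}\le Y$. These edges carry at most $nkY$ in total. Lemma~\ref{lem:compare} now gives $\sum_\ell(\hat\pi_\ell-p^*_\ell)_+\le nkY$.
\end{proof}

\begin{theorem}\label{thm:rounds}
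Let $R=(n+k)\big(\lceil k\ln(6nk^2)\rceil+1\big)$. Starting from $q=0$, the output after $R$ rounds is exactly $p^*$, whichever optimal solutions are chosen along the way.
\end{theorem}
\begin{proof}
By Lemmas~\ref{lem:contract} and~\ref{lem:jump}, each round preserves $0\le q\le p^*$. Let $\Delta_t$ be the deficit at the start of round $t$. Since $\hat\pi$ sums to $T$, the same lemmas give
\[
\Delta_{t+1}\le(1-1/k)\Delta_t\qquad\text{and}\qquad\Delta_{t+1}\le nk^2\mu(\Delta_t).
\]
Suppose $\Delta_{R+1}>0$. Then for each $t\le R$ there is an edge $e$ with $0<f^*_e<6\Delta_t$ and $\Delta_{t+1}\le nk^2f^*_e$. Charge round $t$ to this edge. If rounds $t<t'$ are charged to the same edge $e$, then
\[
f^*_e<6\Delta_{t'}\le6\exp\Big(-\frac{t'-t-1}{k}\Big)\Delta_{t+1}\le6nk^2\exp\Big(-\frac{t'-t-1}{k}\Big)f^*_e .
\]
Hence $t'-t\le\lceil k\ln(6nk^2)\rceil$, and each edge is charged at most $R/(n+k)$ times. But fewer than $n+k$ edges have $f^*_e>0$, a contradiction.
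\end{proof}

\section{Linear Program Characterization}\label{sec:lp}

\begin{theorem}\label{thm:main}
Every $v$ satisfying Assumption~\ref{ass} has an LP formulation with $d=0$ and with
\[
O\big(nk^3(n+k)\log(n+k)\big)
\]
variables and constraints. Up to sign, each entry of $A$ and $D$ is an integer of magnitude $O(nk)$, a valuation $v_{i\ell}$, or $U+1$. If $v$ is integral, then a rational such formulation can be constructed in time polynomial in $n$, $k$ and $\log U$.
\end{theorem}

\subsection{Merging a Sequence of Linear Programs}

Consider a sequence of $L$ linear programs, called \emph{stages}. Stage $h$ minimizes $w_h\cdot z_h$ over its own block of variables $z_h$, subject to constraints that are jointly linear in $(B,z_1,\dots,z_h)$. For fixed $B$, a \emph{partial run} is a sequence $z_1,\dots,z_h$, possibly empty, in which each block is optimal given the earlier ones. A \emph{run} is a partial run of length $L$. Collect the constraints of all stages into one system $Az\ge DB$, and consider
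\begin{equation}\label{eq:merged}
\min\;\sum_{h=1}^L\epsilon^h\,w_h\cdot z_h\quad\text{s.t.}\quad Az\ge DB.
\end{equation}
We need one $\epsilon$ that works for all $B$. We obtain it from the cone decomposition used in~\cite{CGST}.

\begin{lemma}\label{lem:merge}
There is an $\epsilon>0$, depending only on $A$ and $w_1,\dots,w_L$, with the following property. Let $B$ be such that every partial run extends to a run, and the set of runs is bounded. Then~\eqref{eq:merged} has an optimal solution, and every optimal solution is a run. If there are $N$ variables, and all entries of $A$ and the $w_h$ are integers of magnitude at most $M$, one can take $\epsilon=\frac12(NM)^{-N-1}$.
\end{lemma}
\begin{proof}
Let $P_0$ be the feasible set of~\eqref{eq:merged}, and let $P_h$ be the set of minimizers of $w_h\cdot z_h$ over $P_{h-1}$. We show by induction that $P_h$ is nonempty, and that each of its points begins with a partial run of length $h$. This holds for $h=0$, because a run exists.

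Take $z\in P_{h-1}$, keep its first $h-1$ blocks, and complete them to a run $z'$. Then $z'\in P_{h-1}$ and $w_h\cdot z'_h\le w_h\cdot z_h$, strictly unless $z_h$ is optimal for stage $h$. Runs are bounded, so $w_h\cdot z_h$ is bounded below on the polyhedron $P_{h-1}$. Its minimum is therefore attained, and only at points where $z_h$ is optimal for stage $h$. This completes the induction.

It remains to choose $\epsilon$ so that $P_L$ is the optimal set of~\eqref{eq:merged}. For each vector $\sigma$ with entries $\pm1$, the cone $\{y:\sigma_j(Ay)_j\ge0\;\forall j\}$ is finitely generated. Let $\mathcal Y$ be a finite set containing generators of all these cones. Choose $\epsilon$ so that, for each $y\in\mathcal Y$, the sum $\sum_h\epsilon^hw_h\cdot y_h$ has the sign of its first nonzero term, if it has one. This choice does not involve $B$.

Let $z^*\in P_L$ and $z\in P_0$. Write $z-z^*=\sum_y\lambda_yy$ with $\lambda_y>0$, using generators of one cone that contains $z-z^*$. Each coordinate of $A(z^*+\lambda_yy)$ lies between those of $Az^*$ and $Az$, so $z^*+\lambda_yy\in P_0$. Since $z^*\in P_L$, the first nonzero number among $w_1\cdot y_1,\dots,w_L\cdot y_L$, if any, is positive. So the objective value of $z$ is at least that of $z^*$. Equality holds exactly when all these numbers vanish for all the generators used, that is, exactly when $z\in P_L$.

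For integer data, Cramer's rule gives integer generators whose entries are, up to sign, subdeterminants of $A$. Each $w_h\cdot y_h$ is then an integer of magnitude at most $(NM)^{N+1}$, and the stated $\epsilon$ suffices.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} for real valuations]
We write the $R$ rounds of Theorem~\ref{thm:rounds} as a sequence of stages.
\begin{itemize}
\item The programs $\mathrm{Tr}(\tilde c,r)$ and~\eqref{eq:jump} are already stages.
\item A linear definition, such as that of $\Delta$ or $r$, is a stage with equality constraints and zero objective.
\item The maximum of linear expressions $a_j$ in earlier variables is the unique optimum of $\min\{y:y\ge a_j\;\forall j\}$. Minima are symmetric. In particular, $\beta_i(\pi)$ is the unique optimum of $\max\{y:v_{i\ell}y\le\pi_\ell\text{ whenever }v_{i\ell}>0\}$.
\end{itemize}
Let $p$ be the output of the last round. Add the final stage $\mathrm{Tr}(c,p)$, and call its variables $b$.

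Each step of~\eqref{eq:bf} takes $O(nk)$ variables and constraints, and so do Steps 1, 3 and 4. Thus a round has size $O(nk^2)$, and the total size is $O(nk^2R)$. The coefficients are as stated.

By Section~\ref{sec:rounds}, every partial run extends to a run, and every variable of a run lies in $[0,2T]$. So by Lemma~\ref{lem:merge}, the merged program has an optimal solution, and every optimal solution is a run. In a run, $p=p^*$ by Theorem~\ref{thm:rounds}, and $(p,b)$ is a CE by Lemma~\ref{lem:transport}(b).

Conversely, take an optimal solution and replace $b$ by any equilibrium spending matrix. The block $b$ occurs only in the final stage. By Lemma~\ref{lem:transport}(b), the replacement preserves feasibility and the objective value. So every CE is obtained.
\end{proof}

\subsection{Rational Coefficients}

For integral $v$, take $U=\max_{i,\ell}v_{i\ell}$. Only the logarithms in $c$ are irrational. Rounding them one by one could break ties and lose some equilibria, so we round over a coprime basis.

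\begin{lemma}\label{lem:rational}
For integral $v$, a faithful integer cost matrix can be computed in polynomial time.
\end{lemma}
\begin{proof}
Factor refinement~\cite{BDS} finds, in polynomial time, pairwise coprime integers $a_j\ge2$ and integer exponents $m_{ej}\ge0$ with $v_e=\prod_ja_j^{m_{ej}}$ for every positive $v_e$. Let $K=3kU^{k+1}$, and let $\lambda_j$ be an integer within $1$ of $K\ln a_j$. Set $c_e=-\sum_jm_{ej}\lambda_j\le0$ if $v_e>0$.

Consider two lists of at most $k$ positive valuations. If their products are equal, then coprimality makes their total exponents equal, so their costs are equal. Otherwise the products are distinct integers in $[1,U^k]$, and their logarithms differ by at least $U^{-k}$. The cost of each list is within $k\log_2U$ of $-K$ times the logarithm of its product. Since $KU^{-k}>2k\log_2U$, the larger product has the smaller cost.

Finally, give the edges with $v_e=0$ the cost $1+k\max_{e':v_{e'}>0}|c_{e'}|$. Any list of at most $k$ edges that contains such an edge then has positive cost, as required.
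\end{proof}

With these costs, and with $\tilde c$ scaled to be integral, all stages have integer data of polynomial bit length. The weights $\epsilon^h$ from Lemma~\ref{lem:merge} then have polynomial bit length too. This completes the proof of Theorem~\ref{thm:main}.

\section{Limits of Linear Programming Formulations}

\begin{theorem}\label{thm:limits}
The following hold for programs of the form~\eqref{eq:form}, regardless of their size.
\begin{enumerate}
\item[(a)] There is a $0/1$ valuation matrix with seven buyers and four goods for which no program in the variables $z=(p,b,\beta)$ has optimal set $\{(p,b,\beta(p)):(p,b)\text{ is a CE}\}$ for all $B>0$. The same holds with $\beta$ omitted.
\item[(b)] For one buyer and two goods, no single choice of $(A,D,d)$ gives LP formulations for all positive valuations.
\item[(c)] There is a chores market with two workers and two chores for which no program has, for all positive earning requirements on the right-hand side, a nonempty optimal set that projects into the set of CE.
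\end{enumerate}
\end{theorem}
\begin{proof}
(a) The goods are $0,1,2,3$. Each good has a \emph{loyal} buyer who values only that good. For $j=1,2,3$, a \emph{flexible} buyer $j$ with budget $1$ values goods $0$ and $j$, so $\beta_j=\min\{p_0,p_j\}$. The graph of positive valuations is a tree, so the equilibrium vector $z(B)$ is unique.

Suppose the program exists. Let $B$ be the midpoint of $B'$ and $B''$, and put $y=z(B')+z(B'')-2z(B)$. The point $z(B)+y/2$ is feasible for $B$. Hence $y\ne0$ implies $w\cdot y>0$.

For each $j\in\{1,2,3\}$, we use the two triples below. Each entry lists the values for good $0$, for good $j$, and for each of the other two goods.
\begin{center}
\begin{tabular}{l|ccc|ccc}
 & $B'$ & $B$ & $B''$ & $B'$ & $B$ & $B''$\\ \hline
loyal budgets & $4,3,7$ & $3,4,7$ & $2,5,7$ & $3,6,2$ & $4,5,2$ & $5,4,2$\\
prices & $6,4,7$ & $5,5,7$ & $5,5,7$ & $4,6,3$ & $5,5,3$ & $5,5,3$\\
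good bought by $j$ & $j$ & $j$ & $0$ & $0$ & $0$ & $j$
\end{tabular}
\end{center}
The other two flexible buyers buy good $0$ in the first triple, and their own goods in the second.

The two resulting vectors $y$ are nonzero. They are opposite in the prices, in the spending, and in the $\beta$-coordinates of the loyal buyers. Both equal $-1$ in the coordinate $\beta_j$. In the $\beta$-coordinate of each other flexible buyer, the first equals $1$ and the second equals $0$. So the six vectors obtained for $j=1,2,3$ sum to zero. This is impossible, since each has $w\cdot y>0$.

(b) With budget $1$ and valuations $(1,t)$, the equilibrium has $p=b=(1,t)/(1+t)$. Different values of $t$ therefore need different optimal faces. A fixed polyhedron has only finitely many faces.

(c) In a chores CE, prices are positive, each chore is done once, and each worker earns exactly her requirement from chores of minimum disutility per unit of pay. Let the disutilities be $(1,2)$ and $(2,1)$, and let the requirements be $a$ and $1-a$, where $0<a<1$. Then $p_1+p_2=1$. The first worker strictly prefers chore $1$ when $p_1>1/3$, and the second does so when $p_1>2/3$. So the equilibrium values of $p_1$ are
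\[
2/3\;\text{ if }a\le2/3,\qquad a\;\text{ if }1/3\le a\le2/3,\qquad 1/3\;\text{ if }a\ge1/3.
\]
The optimal set of an LP is convex, so the program selects one value $p_1(a)$. Where it is nonempty, the optimal set is Lipschitz continuous in the right-hand side, in the Hausdorff distance~\cite{MS}. So $p_1(a)$ is continuous. It equals $2/3$ for $a<1/3$, and hence for all $a<2/3$. Likewise, it equals $1/3$ for all $a>1/3$. These conflict at $a=1/2$.
\end{proof}

\appendix

\section{Spending Constraints and Workers}\label{app:segments}

A \emph{segmented market} has $m$ segments. Segment $s$ has an owner, a good $\ell(s)$, a rate $v_s\in\{0\}\cup[1,U]$, and finite bounds $L_s\le C_s$. Agent $i$ has a net budget $B_i\in\R$. A \emph{flow} is a vector $b$ with $L\le b\le C$ whose sum over the segments of each agent $i$ is $B_i$. The revenue of a good is the sum of $b$ over its segments. A CE is a flow with revenue $p>0$ in which each agent maximizes $\sum_sv_sb_s/p_{\ell(s)}$ over her own segments, taking $p$ as given.

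A buyer with spending-constraint utility~\cite{Vazirani} has $L_s=0$. A worker of~\cite{Labor} with earning requirement $E$ has net budget $-E$, and one segment per task with bounds $[-E,0]$ and rate equal to her disutility. Market clearing then says that demand equals the labor supplied plus one unit of stock.

Call $(B,L,C)$ \emph{admissible} if the following two conditions hold.
\begin{enumerate}
\item[(i)] Every nonnegative vector with sum $T=\sum_iB_i$ is the revenue of some flow.
\item[(ii)] There is a CE $(p^*,b^*)$ in which all segments of rate zero are at their lower bounds.
\end{enumerate}
Any market of such buyers and workers that has positive rates and a CE can be made admissible. Give each buyer $i$ a segment of rate zero with bounds $[0,B_i]$ on every good. This does not change the equilibria.

\begin{theorem}
For fixed segments and rates, there is an LP of size polynomial in $m$ and $k$, with $(B,L,C)$ appearing only linearly on the right-hand side, whose optimal solutions project exactly onto the CE for all admissible $(B,L,C)$.
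\end{theorem}

\begin{proof}
A \emph{swap} $a=(s,s')$ is a pair of distinct segments with the same owner and $v_{s'}>0$. View it as an arc $\ell(s')\to\ell(s)$ with gain $\gamma_a=v_s/v_{s'}\le U$. Its \emph{room} in a flow $f$ is $\rho_a(f)=\min\{f_s-L_s,\;C_{s'}-f_{s'}\}$. It is \emph{violated} at $\pi$ if $\pi_{\ell(s)}>\gamma_a\pi_{\ell(s')}$. In a CE, violated swaps have no room. There are at most $m^2$ swaps.

Let $f$ be any flow, and suppose two segments of one agent satisfy $f_s>b^*_s$ and $f_{s'}<b^*_{s'}$. By (ii) and the optimality of $b^*$ for that agent,
\begin{equation}\label{eq:swap}
v_{s'}>0\qquad\text{and}\qquad v_s/p^*_{\ell(s)}\le v_{s'}/p^*_{\ell(s')}.
\end{equation}

\emph{Comparison.} Let $f$ have revenue $r$, let $\pi\in\R^k$, and let $V_\ell$ be the total room in $f$ of the swaps into $\ell$ that are violated at $\pi$. We claim that
\begin{equation}\label{eq:compare2}
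\sum_\ell(\pi_\ell-p^*_\ell)_+\le\sum_\ell(\pi_\ell-r_\ell+V_\ell)_+ .
\end{equation}
Write $f-b^*$ as a sum of transfers from $s'$ to $s$, one for each of some pairs as in~\eqref{eq:swap}. Each transfer is at most the room of $a=(s,s')$ in $f$. Let $G=\{\ell:\pi_\ell>p^*_\ell\}$. If $\ell(s)\in G$ and $\ell(s')\notin G$, then
\[
\pi_{\ell(s)}>p^*_{\ell(s)}\ge\gamma_ap^*_{\ell(s')}\ge\gamma_a\pi_{\ell(s')},
\]
so the swap is violated. Hence $r(G)-p^*(G)\le V(G)$, which gives~\eqref{eq:compare2}. Applied to another CE, \eqref{eq:compare2} shows that its prices are at most $p^*$. They have the same sum, so they equal $p^*$.

\emph{Route.} Define $c$ and $\tilde c$ on segments as in Section~\ref{sec:transport}, and let $\mathrm{Tr}(c,r)$ range over the flows with revenue $r$. It is feasible by (i). The proof of Lemma~\ref{lem:transport}(a) shows that, in an optimal flow, closed walks of swaps with positive room have gain at least $1$.

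For a flow $b$ with revenue $p^*$, decompose $b-b^*$ into cycles of the agent--good multigraph whose signs agree with it. By~\eqref{eq:swap}, each cycle has nonnegative cost and raises no agent's objective. It has zero cost exactly when it changes no agent's objective. So the optimal solutions of $\mathrm{Tr}(c,p^*)$ are exactly the equilibrium flows.

Define $\Delta$, $r$, $f$ and $f^*$ as before. The decomposition in Lemma~\ref{lem:transport}(c) respects both bounds on each segment, so $|f_s-f^*_s|\le\Delta$ for all $s$.

\emph{Certify.} Run the recursion of Lemma~\ref{lem:bf} over all swaps $a=(s,s')$, with floors $\theta_a=r_{\ell(s)}-m^2\rho_a(f)$. Swaps with no room have no effect, so the lemma applies. At the fixed point $\pi$, each violated swap into $\ell$ has room at most $(r_\ell-\pi_\ell)/m^2$. By~\eqref{eq:compare2}, we get $\pi\le p^*$. Also, $\pi_\ell=r_\ell$ for some $\ell$.

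\emph{Jump.} Call the $2m$ functions $\omega(b)=b_s-L_s$ and $\omega(b)=C_s-b_s$ the \emph{margins}. Minimize $Y\ge0$ over flows $g$ with revenue $\hat\pi$, subject to
\begin{align*}
\omega(g)&\le2(\omega(f)-2\Delta)_++Y &&\text{for all margins }\omega,\\
\hat\pi_{\ell(s)}-\gamma_a\hat\pi_{\ell(s')}&\le\big(q_{\ell(s)}-\gamma_aq_{\ell(s')}+\Delta-(U+1)(\rho_a(f)-\Delta)_+\big)_+ &&\text{for all swaps }a=(s,s').
\end{align*}
If $\rho_a(f)>\Delta$, then $\rho_a(f^*)>0$, so $a$ is not violated at $p^*$. Otherwise, the constraint for $a$ holds at $p^*$ because $q_\ell\le p^*_\ell\le q_\ell+\Delta$ for all $\ell$. A margin with $\omega(f^*)\ge6\Delta$ satisfies $\omega(f^*)\le2(\omega(f)-2\Delta)$. So $g=f^*$ is feasible when $Y$ is the largest margin of $f^*$ below $6\Delta$, or $0$ if there is none.

If $\rho_a(f)>2\Delta$, then $a$ is not violated at $p^*$, so $q_{\ell(s)}-\gamma_aq_{\ell(s')}\le U\Delta$ and the right-hand side for $a$ is zero. Therefore a swap violated at $\hat\pi$ has $\rho_a(f)\le2\Delta$, and hence $\rho_a(g)\le Y$. By~\eqref{eq:compare2}, we get $\hat\pi_\ell-m^2Y\le p^*_\ell$ for all $\ell$.

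\emph{Update and merge.} Set $q^+_\ell=\max\{q_\ell,\pi_\ell,\hat\pi_\ell-m^2Y\}$. The new deficit is at most $\min\{(1-1/k)\Delta,\;km^2Y\}$. Charge the rounds to the $2m$ margins of $f^*$, as in Theorem~\ref{thm:rounds}. This shows that $q=p^*$ after $(2m+1)(\lceil k\ln(6km^2)\rceil+1)$ rounds, each of size $O(km^2)$.

Let $p$ be the output, and append the stage $\mathrm{Tr}(c,p)$. Every partial run extends to a run, and runs are bounded because flows are. Lemma~\ref{lem:merge}, with $(B,L,C)$ in place of $B$, completes the proof as for Theorem~\ref{thm:main}.
\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{Adsul} B.~Adsul, Ch.~S.~Babu, J.~Garg, R.~Mehta, M.~Sohoni. A simplex-like algorithm for Fisher markets. \emph{SAGT}, 2010.
\bibitem{BDS} E.~Bach, J.~Driscoll, J.~Shallit. Factor refinement. \emph{J. Algorithms} 15, 1993.
\bibitem{BHKL} A.~E.~Black, C.~Hertrich, S.~Kober, G.~Loho. Two linear programs are better than one. arXiv:2610.15909, 2026.
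\bibitem{BMSY} A.~Bogomolnaia, H.~Moulin, F.~Sandomirskiy, E.~Yanovskaya. Competitive division of a mixed manna. \emph{Econometrica} 85, 2017.
\bibitem{Labor} B.~R.~Chaudhury, C.~Kroer, R.~Mehta, T.~Nan, Z.~Yang. Competitive equilibrium in labor economies through the lens of goods and chores Fisher markets. arXiv:2606.15060, 2026.
\bibitem{Cole} R.~Cole, N.~Devanur, V.~Gkatzelis, K.~Jain, T.~Mai, V.~Vazirani, S.~Yazdanbod. Convex program duality, Fisher markets, and Nash social welfare. \emph{EC}, 2017.
\bibitem{CGST} W.~Cook, A.~M.~H.~Gerards, A.~Schrijver, \'E.~Tardos. Sensitivity theorems in integer linear programming. \emph{Math. Programming} 34, 1986.
\bibitem{DPSV} N.~Devanur, C.~Papadimitriou, A.~Saberi, V.~Vazirani. Market equilibrium via a primal-dual algorithm for a convex program. \emph{J. ACM} 55, 2008. Preliminary version in \emph{FOCS} 2002.
\bibitem{DLR} D.~Dobkin, R.~Lipton, S.~Reiss. Linear programming is log-space hard for P. \emph{Inform. Process. Lett.} 8, 1979.
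\bibitem{Eaves} B.~C.~Eaves. A finite algorithm for the linear exchange model. \emph{J. Math. Econom.} 3, 1976.
\bibitem{EG} E.~Eisenberg, D.~Gale. Consensus of subjective probabilities: the pari-mutuel method. \emph{Ann. Math. Statist.} 30, 1959.
\bibitem{GMSV} J.~Garg, R.~Mehta, M.~Sohoni, N.~Vishnoi. Towards polynomial simplex-like algorithms for market equilibria. \emph{SODA}, 2013.
\bibitem{GargVegh} J.~Garg, L.~V\'egh. A strongly polynomial algorithm for linear exchange markets. \emph{STOC}, 2019.
\bibitem{HGL} A.~Hempel, P.~Goulart, J.~Lygeros. Every continuous piecewise affine function can be obtained by solving a parametric linear program. \emph{European Control Conference}, 2013.
\bibitem{HL} C.~Hertrich, G.~Loho. Neural networks and (virtual) extended formulations. arXiv:2411.03006, 2024.
\bibitem{HS} C.~Hertrich, L.~Sering. ReLU neural networks of polynomial size for exact maximum flow computation. \emph{IPCO}, 2023.
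\bibitem{KMN} C.~Kroer, R.~Mehta, T.~Nan. The complexity of computing a competitive equilibrium in Fisher markets with chores. arXiv:2611.11556, 2026.
\bibitem{Liu} Q.~Liu, S.~Ma, Y.~Tao, M.~Yang, W.~Zheng. Competitive equilibrium for linear chores is CLS-complete. arXiv:2611.06589, 2026.
\bibitem{MS} O.~L.~Mangasarian, T.-H.~Shiau. Lipschitz continuity of solutions of linear inequalities, programs and complementarity problems. \emph{SIAM J. Control Optim.} 25, 1987.
\bibitem{Orlin} J.~B.~Orlin. Improved algorithms for computing Fisher's market clearing prices. \emph{STOC}, 2010.
\bibitem{SS} H.~D.~Sherali, A.~L.~Soyster. Preemptive and nonpreemptive multi-objective programming: relationship and counterexamples. \emph{J. Optim. Theory Appl.} 39, 1983.
\bibitem{Shioura} A.~Shioura. Minimization of an M-convex function. \emph{Discrete Appl. Math.} 84, 1998.
\bibitem{Shmyrev} V.~I.~Shmyrev. An algorithm for finding equilibrium in the linear exchange model with fixed budgets. \emph{J. Appl. Ind. Math.} 3, 2009.
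\bibitem{Vazirani} V.~Vazirani. Spending constraint utilities with applications to the Adwords market. \emph{Math. Oper. Res.} 35, 2010.
\bibitem{Vegh} L.~V\'egh. A strongly polynomial algorithm for a class of minimum-cost flow problems with separable convex objectives. \emph{SIAM J. Comput.} 45, 2016.
\end{thebibliography}

\end{document}
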